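\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\real}{\mathbb{R}}
\newcommand{\ints}{\mathbb{Z}}
\newcommand{\lop}{\mathcal{L}}
\DeclareMathOperator{\Rm}{Rm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title{Ricci flow with curvature blowing up faster than any power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Ricci flow on $S^2\times S^2$ whose curvature, as the first singular time $T$ is approached, exceeds every power of $(T-t)^{-1}$. Thus there is no polynomial bound for the blow-up rate of closed Ricci flows in any dimension $n\geq4$, even if the exponent may depend on the solution. The singularity has two scales. The larger is modeled on the $\ints_2$ quotient of the Bryant soliton. At its tip sits an Eguchi--Hanson space, which shrinks exponentially in the time of the soliton.

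We work with Berger warped products and find the solution by a shooting argument.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Description of the singularity}
In this paper we show that a Ricci flow on a closed manifold can become singular faster than any polynomial rate.

Start with a rotationally symmetric metric on $S^4$, and replace its cross sections $S^3$ by $\real P^3$. The Ricci flow equation does not notice the change, but the two poles are now orbifold points. Resolve each of them with a tiny Eguchi--Hanson space. The result is a smooth metric on $S^2\times S^2$ containing two tiny spheres, which we call bolts. A bolt loses area at a relative rate comparable to the curvature of the orbifold around it.

Now adjust the metric so that it lies on the border between pinching at the equator and becoming convex. The orbifold then forms a degenerate neckpinch, and near each pole it resembles a steady Bryant soliton. Since the soliton is steady, its curvature takes a very long time to double when measured on its own clock. The bolt shrinks exponentially during all of that time. So each doubling of the outer curvature multiplies the curvature of the bolt by a factor which tends to infinity.

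\subsection{Rates of blow-up}
At the first singular time of a closed Ricci flow one has $\max|\Rm|\geq c(T-t)^{-1}$. Hamilton \cite{Ham} predicted that degenerate neckpinches blow up faster, and Gu and Zhu \cite{GZ} proved that such Type II singularities exist. Angenent, Isenberg and Knopf \cite{AIK} realized the rates $(T-t)^{-2+2/k}$, $k\geq3$, on spheres. In high dimensions, Stolarski \cite{Sto} found for each $N$ a closed solution which is faster than $(T-t)^{-N}$. The recent preprint \cite{OAI} gives two-sided power laws with arbitrarily large exponents, in a fixed high dimension and with bounded scalar curvature. In both works the solution depends on the exponent.

This leaves the question of whether every closed solution satisfies
\begin{equation}\label{poly}
\max|\Rm|\leq C(T-t)^{-N}\qquad\text{for some $C$ and $N$.}
\end{equation}
To our knowledge no counterexample was known in any dimension, and in dimension four no closed solution was known to reach the rate $(T-t)^{-2}$.

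The work closest to ours is that of Appleton \cite{App}. He constructed singularities modeled on the Eguchi--Hanson space on the noncompact manifold $TS^2$. He listed their possible blow-up limits, including the Bryant quotient, and left open which of the larger scale limits occur. That the curvature at an orbifold point drives the size of a bubble placed there is known from the ancient and immortal solutions of Brendle and Kapouleas \cite{BK} and of Deruelle and Ozuch \cite{DO}.

A related picture appears in Carson's work \cite{Car} on flows out of pinched discs. He points out that a warped product flow sees only the Einstein constant of its fiber, so that a Bryant tip may carry a conical ``scar'', and he discusses smooth doubly warped tips which degenerate to such a scar. Here the flow itself drives that degeneration. As in his work, preserved gradient bounds control the coupling between two warping functions, and barriers are taken to be functions of one of them. We follow him in obtaining regularity at the tip from the quantity $(1-\phi_s)/\phi^2$.

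\subsection{Precise statements}

\begin{theorem}\label{main}
There is a smooth $U(2)$-invariant metric of positive scalar curvature on $S^2\times S^2$ whose maximal Ricci flow $g(t)$, $t\in[0,T)$, has $T<\infty$ and the following properties.
\begin{enumerate}
\item There is a totally geodesic round two-sphere whose area is $o((T-t)^N)$ for every $N$. In particular
\[
\lim_{t\nearrow T}\,(T-t)^N\max|\Rm_{g(t)}|=\infty\qquad\text{for every }N.
\]
\item If $g(t)$ is rescaled so that this sphere has fixed area, and based on the sphere, then it converges as $t\nearrow T$ to the Eguchi--Hanson space in the pointed Gromov--Hausdorff sense.
\item There are $t_j\nearrow T$ and $S_j\to\infty$ such that the flows $S_j\,g(t_j+t/S_j)$, $t\leq0$, converge smoothly away from the sphere to the $\ints_2$ quotient of the Bryant soliton.
\end{enumerate}
\end{theorem}

Taking products with flat tori shows that \eqref{poly} fails in every dimension $n\geq4$.

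\begin{remark}
We do not determine the exact rate. If the Bryant region follows the rate $(T-t)^{-3/2}$ from \cite{AIK}, then \eqref{bolt} below suggests that $\log\max|\Rm|$ is comparable to $(T-t)^{-1/2}$. This is not proved here.
\end{remark}

\subsection{Description of the proof}
The full curvature tensor is dominated by the bubble, so it is the wrong quantity to rescale by. In Section \ref{warped} we introduce two functions $\Lambda$ and $K$ which scale like curvature and vanish on the Eguchi--Hanson space. They satisfy a quadratic reaction-diffusion system with bounded reaction coefficients, however small the bolt is. Moreover $\Lambda$ is, up to a constant, exactly the rate at which the bolt shrinks.

Section \ref{existence} sets up the shooting argument, whose idea goes back to \cite{Ham,GZ}, and proves Theorem \ref{main} assuming Proposition \ref{steady}. That proposition is proved in Section \ref{tip}. There we rescale by the maximum of $K$ and obtain a rotationally symmetric ancient solution. The two outcomes excluded by the shooting correspond to this solution being flat or compact, so it must be the Bryant soliton. A barrier then carries this information into the bubble.

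\section{Warped products}\label{warped}

\subsection{Ricci flow on Berger warped products}
Let $\sigma_1,\sigma_2,\sigma_3$ be the left-invariant orthonormal coframe of the unit $\real P^3$. View $M=S^2\times S^2$ as the double of the disc bundle of $TS^2$. We consider metrics
\begin{equation}\label{form}
g=s'(x)^2dx^2+a(x)^2\sigma_1^2+b(x)^2(\sigma_2^2+\sigma_3^2),\qquad 0<x<2,
\end{equation}
which are invariant under the reflection $x\mapsto2-x$. We write $ds=s'dx$, with $s=0$ at $x=0$. The metric is smooth on $M$ when, at $s=0$, the function $a$ is odd with $a_s=2$ and the function $b$ is even and positive. The orbits $x=0,2$ are the bolts, and $x=1$ is the equator. Put $b_0=b|_{x=0}$. A bolt is a totally geodesic sphere of area $\pi b_0^2$ and curvature $4/b_0^2$.

The form \eqref{form} is characterized by its symmetries, so Ricci flow preserves it. Time derivatives are taken with $x$ fixed. Let
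\[
Q=\frac ab,\qquad \alpha=\frac{a_s}a,\qquad\beta=\frac{b_s}b,\qquad
\Box=\partial_t-\partial_s^2-(\alpha+2\beta)\partial_s .
\]
The Ricci flow equations and the scalar curvature are (see \cite{App})
\begin{gather}
\Box\log a=-\frac{2Q^2}{b^2},\qquad \Box\log b=\frac{2Q^2-4}{b^2},\qquad
\partial_t\log s'=\frac{a_{ss}}a+\frac{2b_{ss}}b,\label{rf}\\
R=-\frac{2a_{ss}}a-\frac{4b_{ss}}b-4\alpha\beta-2\beta^2+\frac{8-2Q^2}{b^2}.\label{scal}
\end{gather}
We will use
\[
u=1-Q^2,\qquad p=a_s,\qquad\xi=\frac{b_s}Q,\qquad
\Lambda=\frac{1-\xi}{b^2},\qquad K=\frac{2-Q^2-p}{a^2}.
\]
All of these are smooth and even at $s=0$. They are also smooth at $x=2$, except that $K\to+\infty$ there. The equations $\Lambda=K=0$ define the Eguchi--Hanson metric. If $Q\equiv1$ then $\Lambda=K=(1-b_s)/b^2$. Note that
\begin{equation}\label{Qs}
bQ_s=p-Q^2\xi=2u-a^2(K-\Lambda).
\end{equation}

Let $\lop=\partial_t-\partial_s^2-(3\alpha+2\beta)\partial_s$ and $V=ab^2$. In Appendix \ref{app} we derive
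\begin{align}
(\partial_t-\partial_s^2-3\beta\partial_s)Q&=4Qu/b^2,\label{eQ}\\
\lop\Lambda&=2Q^2\Lambda(2K+\xi\Lambda),\label{eL}\\
\lop K&=2(p+2Q^2)\Lambda^2,\label{eK}\\
\lop b^2&=-8+4Q^2(1-\xi^2)-4p\xi,\label{eb}\\
\partial_t\log V&=-\tfrac12R+2\alpha\beta+\beta^2-(4-Q^2)/b^2,\label{eV}\\
\tfrac{d}{dt}\log b_0^2&=-8\Lambda(0,t).\label{bolt}
\end{align}
On functions which are even at a bolt, $\lop$ acts there as $\partial_t-4\partial_s^2$. So the bolts count as interior points in the maximum principle for $\lop$.

\subsection{The gradient bounds}
We call a metric \emph{admissible} if $R>0$, $Q\leq1$ and $0\leq\Lambda\leq K$. Up to notation, the last three inequalities are among those found by Appleton in the noncompact case.

\begin{lemma}\label{grad}
Ricci flow preserves admissibility. An admissible solution has a finite maximal time $T$ and satisfies
\begin{equation}\label{bounds}
|\xi|\leq1,\quad |b_s|\leq1,\quad|p|\leq2-Q^2,\quad K\leq\frac4{a^2},\quad\lop\Lambda\geq0,\quad\lop K\leq6K^2.
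\end{equation}
The quantities $V(x,t)$, $b_0(t)$ and $\max b(\cdot,t)$ are nonincreasing in $t$.
\end{lemma}

\begin{proof}
Positivity of $R$ is preserved and forces $T<\infty$. Equation \eqref{eQ} preserves $Q\leq1$. Since $Q^2K$ is bounded on compact time intervals, \eqref{eL} preserves $\Lambda\geq0$. By \eqref{Qs}, \eqref{eL} and \eqref{eK},
\[
\lop(K-\Lambda)=4u\Lambda^2-2\Lambda(a^2\Lambda+2Q^2)(K-\Lambda),
\]
so $K\geq\Lambda$ is preserved.

These inequalities say that $\xi\leq1$ and $bQ_s\leq2u$ on all of $M$. The reflection changes the signs of $\xi$ and $Q_s$, so $|\xi|\leq1$ and $|bQ_s|\leq2u$. Now \eqref{bounds} follows from \eqref{Qs}, \eqref{eL} and \eqref{eK}. Also
\[
b^2(2\alpha\beta+\beta^2)=2p\xi+Q^2\xi^2\leq4-Q^2,
\]
so $V_t\leq0$ by \eqref{eV}. The last two claims follow from \eqref{bolt} and \eqref{rf}.
\end{proof}

From now on all solutions are admissible, and we work on the half $x\in[0,1]$.

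\subsection{The $b$ coordinate}
An upper bound for $K$ makes $b$ a good coordinate near the bolt.

\begin{lemma}\label{coord}
Suppose $K\leq S$ on $[0,1]$ at some time. Then the set $\{b^2S\leq\frac12\}$ is empty or an interval $[0,x']$ with $x'<1$. On it,
\[
\xi\geq\tfrac12,\qquad p\geq\tfrac12,\qquad\lop b^2\leq-4,\qquad u\leq(b_0/b)^4+b^2S.
\]
\end{lemma}

\begin{proof}
On this set $\xi=1-b^2\Lambda\geq\frac12$ and $p=2-Q^2-a^2K\geq\frac12$. So $b$ is increasing there, which gives the form of the set, since $\xi=0$ at the equator. The third inequality follows from \eqref{eb}. By \eqref{Qs},
\[
b\frac{du}{db}=-\frac{2bQ_s}{\xi}\leq-4u+4b^2S.
\]
Multiply by $b^3$ and integrate from $b=b_0$, where $u=1$.
\end{proof}

\subsection{Results we quote}
We use Shi's local derivative estimates and the following four results. The first two concern closed solutions, for as long as they exist.
\begin{itemize}
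\item[(P1)] \cite[Theorem 10.1]{Per} There are $\delta,\tau,C>0$ as follows. If at time $t$ we have $R\geq0$ and the ball $B(q,r)$ is $(1+\delta)$-bilipschitz to a Euclidean domain, then $|\Rm|(q,t+\tau r^2)\leq Cr^{-2}$.
\item[(P2)] \cite[Theorem 10.3]{Per}, \cite{Lu} If at time $t$ we have $|\Rm|\leq r^{-2}$ on $B(q,r)$, and this ball has volume at least $vr^4$, then $|\Rm|(q,\cdot)\leq Cr^{-2}$ on $[t,t+\tau r^2]$. Here $C$ and $\tau$ depend only on $v$.
\item[(Z)] \cite{Zha} A complete ancient solution with vanishing Weyl tensor at all times has nonnegative curvature operator.
\item[(B)] \cite{LZ}, extending \cite{Bre} A complete, noncompact, $\kappa$-noncollapsed, rotationally symmetric ancient solution with bounded and positive curvature operator is a Bryant soliton.
\end{itemize}

\section{Existence}\label{existence}

\subsection{Two open conditions}
The constant $\theta>0$ below is fixed in the proof of Lemma \ref{exclusive}.

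\begin{definition}
A metric is \emph{monotone} if $p>0$ and $\xi>0$ on $[0,1)$, and $a_{ss}<0$ and $b_{ss}<0$ at the equator. It is \emph{pinched} if there is $x_1\in(0,1)$ such that, with $r=b(x_1)$:
\begin{itemize}
\item at all points of distance at most $r/4$ from the orbit $x_1$, we have $Q>\frac34$ and the sectional curvatures are less than $2r^{-2}$ in absolute value;
\item $Q>\frac34$ on $[x_1,1]$, and $b<\theta r$ somewhere on $[x_1,1]$.
\end{itemize}
\end{definition}

Both conditions are open in the smooth topology.

\begin{lemma}\label{exclusive}
If $\theta$ is a sufficiently small universal constant, then no solution has both a monotone time slice and a pinched time slice.
\end{lemma}

\begin{proof}
The system \eqref{ab} for $\alpha$ and $\beta$ is cooperative, and its zeroth order coefficients are bounded above on compact time intervals. Both functions vanish at $x=1$, while $\beta=0$ and $\alpha=+\infty$ at $x=0$. So $\alpha,\beta\geq0$ is preserved. Hence $V$ is nondecreasing on $[0,1]$ at all times after a monotone slice. It suffices to show that this fails at all times after a pinched slice.

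Suppose the solution is pinched at time $t$. By (P2) there is a universal $\tau>0$ such that $Q\geq\frac23$ and $b\geq r/2$ at $x_1$ during $J=[t,t+\tau r^2]\cap[0,T)$. Thus $V(x_1,\cdot)\geq r^3/12$ during $J$. By \eqref{eQ} and the reflection symmetry, $Q\geq\frac23$ on $[x_1,1]\times J$.

Take $\theta=\min(\frac13,\frac12\sqrt\tau)$. The function $m=\min_{[x_1,1]}V$ is nonincreasing and starts below $\theta^3r^3<r^3/12$. So during $J$ we have $m<V(x_1,\cdot)$, and the minimum is attained where $\alpha+2\beta=0$. At such a point \eqref{eV} gives $\partial_t\log V\leq-3/b^2$, and therefore
\[
\partial_tV^{2/3}\leq-2Q^{2/3}\leq-1.
\]
(This is a version of Hamilton's argument for minimal spheres \cite{Ham}.) It follows that $T\leq t+\theta^2r^2$. Hence $J=[t,T)$, and $m<V(x_1,\cdot)$ throughout $[t,T)$.
\end{proof}

\subsection{The initial metrics}

\begin{lemma}\label{initial}
For all large $Y$ there is a continuous family $g_{\mu,Y}$, $\mu\in[0,1]$, of admissible metrics such that $g_{0,Y}$ is monotone and $g_{1,Y}$ is pinched. Uniformly in $\mu$ and $Y$, we have $b\leq B$, $b_0\leq Ce^{-Y}$, and $K\leq C$ on $[0,1]$. As $Y\to\infty$ the metrics converge smoothly on each set $\{b\geq\delta\}$, uniformly in $\mu$, to metrics with $Q\equiv1$.
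\end{lemma}

\begin{proof}
Fix a large $L$. Let $\zeta_0(y)=-\tanh y$. Let $\zeta_1$ be a smooth odd function on $\real$ such that
\begin{gather*}
\zeta_1=-\tanh(y+L)\ \text{ for }y\leq-L+\tfrac12,\qquad
\zeta_1\leq-\tfrac14\ \text{ on }[-L+\tfrac12,-2],\\
|\zeta_1|\leq\tfrac12\ \text{ and }\ \zeta_1'\leq\tfrac12\ \text{ on }[-L+\tfrac12,0].
\end{gather*}
Put $\zeta_\mu=(1-\mu)\zeta_0+\mu\zeta_1$. By convexity, $|\zeta_\mu|<1$ and $\zeta_\mu'+\zeta_\mu^2<1$. For $y\leq-L$ we also have $\zeta_\mu'\leq0$ and $1-\zeta_\mu\leq Ce^{2y}$.

We use a coordinate $y\in[-Y,Y]$, affine in $x$, with $ds=b\,dy$. Let $\lambda(y)$ be smooth, even and convex, with $\lambda=|y|$ for $|y|\geq1$. Let $\hat y(y)$ be smooth and nondecreasing on $[-Y,0]$, constant near $-Y$, equal to $y$ for $y\geq-Y+1$, and within $1$ of $y$. On $[-Y,0]$ define
\[
Q=\tanh\big(2Y-2\lambda(y)\big),\qquad\xi=\zeta_\mu(\hat y),\qquad(\log b)_y=Q\xi,\qquad b|_{y=0}=1,
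\]
and extend by reflection. At $y=-Y$ the function $Q$ is odd with derivative $2$ and $b$ is even, so the metric is smooth.

We have $Q<1$, $|\xi|<1$ and $|bQ_s|=2u|\lambda'|\leq2u$, which gives $0\leq\Lambda\leq K$. The integral of $1-Q\xi$ over $[-Y,0]$ is bounded independently of $Y$, so $b$ is comparable to $e^y$. This gives the bounds for $b$, $b_0$ and $\Lambda$. By \eqref{Qs}, $K=\Lambda$ for $y\leq-1$.

On compact sets of $y$ the metrics converge smoothly to
\[
\phi_\mu^2(dy^2+g_{\real P^3}),\qquad \phi_\mu=\exp\int_0^y\zeta_\mu,
\]
whose scalar curvature is $6\phi_\mu^{-2}(1-\zeta_\mu^2-\zeta_\mu')>0$. So for large $Y$ we have $R>0$ and $K\leq C$ on $[-L,0]$. On $[-Y,-L]$ we have $p=2u+Q^2\xi$, and \eqref{scal} becomes
\[
b^2R=24u(1-\xi)+6Q^2(1-\xi^2)-6Q\xi_y>0.
\]
Thus the metrics are admissible.

For $\mu=0$, both $\xi$ and $p=Q^2\xi-2u\lambda'$ are positive for $y<0$ and have negative derivative at $y=0$. So the metric is monotone. For $\mu=1$, the limit metric near $y=-L$ is a neighborhood of an equator in a round orbifold of radius $r=\phi_1(-L)\geq e^{(L-3)/4}$, while $\phi_1(0)=1$. If $L$ is fixed so that $\theta r>1$, the metric is pinched for large $Y$.
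\end{proof}

Call the solution starting from $g_{\mu,Y}$ \emph{critical} if none of its time slices is monotone or pinched. The set of $\mu$ for which some slice is monotone is open and contains $0$. The set for which some slice is pinched is open and contains $1$. These sets are disjoint by Lemma \ref{exclusive}. Therefore \emph{for every large $Y$ there is a critical solution}.

\subsection{Outer control}
Let $\epsilon=1/(8\sqrt B)$. Fix $S_*>\max(4,4\epsilon^{-2})$ larger than the bound for $K$ in Lemma \ref{initial}. From now on $Y$ is so large that initially $1-Q<\epsilon\sqrt b$ on $\{b\geq1/S_*\}$. Define
\[
S(t)=\max\Big\{S_*,\ \max_{[0,1]\times[0,t]}K\Big\}.
\]
We call $t$ a \emph{record time} if $\max_{[0,1]}K(\cdot,t)=S(t)$. We say that \emph{the bolt is small} on a time interval if $b_0\leq S^{-2}$ there. The next lemma shows that this keeps the cross sections nearly round wherever $b_0\ll b\ll1$.

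\begin{lemma}\label{round}
If the bolt is small on $[0,t]$, then during this interval
\[
1-Q\leq(b_0/b)^4+\epsilon\sqrt b.
\]
In particular $Q>\frac34$ wherever $b\geq2b_0$.
\end{lemma}

\begin{proof}
Where $b\leq1/S$, Lemma \ref{coord} gives $1-Q\leq u\leq(b_0/b)^4+b$, which suffices. Where $b=1/S$ it gives $1-Q\leq2b<\epsilon\sqrt b$.

We claim that $1-Q<\epsilon\sqrt b$ on $\{b\geq1/S\}$. This holds initially and on the boundary of that region. Let $\lop_0=\partial_t-\partial_s^2-3\beta\partial_s$. By \eqref{rf} and \eqref{bounds},
\[
b\,\lop_0b=-4+2Q^2(1-\xi^2)+p\xi\geq-6,\qquad\text{so}\qquad\lop_0\sqrt b\geq-3b^{-3/2}.
\]
At a first point of equality we have $Q\geq\frac78$, so \eqref{eQ} gives $\lop_0(1-Q)\leq-6\epsilon b^{-3/2}$. Then $\lop_0(1-Q-\epsilon\sqrt b)<0$ at that point, which is impossible.
\end{proof}

\begin{lemma}\label{times}
\begin{enumerate}
\item There are $t_*>0$ and $C$, independent of $\mu$ and $Y$, such that $S(t)\leq C$ for $t\leq t_*$.
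\item If the bolt is small on $[0,T)$, then $S$ is unbounded.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The initial metrics have uniformly bounded geometry near the region $y\in[-L,0]$. By (P2), $a$ stays bounded below there for a uniform time, and so $K\leq4/a^2$ stays bounded. On the remaining region apply the maximum principle to $\lop K\leq6K^2$.

(2) Suppose $S$ is bounded. By \eqref{bolt}, $b_0$ is bounded below. Near the bolt we then have $|p-2|\leq Cs^2$ and $|b-b_0|\leq s$, uniformly in time. So on $\{s\leq\delta\}$ the metric is $(1+C\delta)$-bilipschitz to the smooth metric $ds^2+4s^2\sigma_1^2+b_0^2(\sigma_2^2+\sigma_3^2)$.

On $\{s\geq\delta/2\}$ both $a$ and $b$ are bounded below. Indeed, $p\geq\frac12$ where $b\leq2b_0$, and $Q>\frac34$ elsewhere. Both functions are also bounded above and uniformly Lipschitz in $s$.

Hence there is one radius $r>0$ at which (P1) applies at every point and every time. The curvature then stays bounded as $t\nearrow T$, a contradiction.
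\end{proof}

\subsection{Proof of the main theorem}
The following is proved in Section \ref{tip}. Its constants do not depend on $\mu$ or $Y$.

\begin{proposition}\label{steady}
There is $c\in(0,1)$, and for every $A\geq1$ a number $S_A$, with the following property. Let $t$ be a record time of a critical solution, with $S(t)\geq S_A$, and suppose the bolt is small on $[0,t]$. Then $t\geq A/S(t)$, and
\[
\Lambda(0,t')\geq c\,S(t)\qquad\text{for all }t'\in[t-A/S(t),\,t].
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Gamma=2/c$, and fix $A\geq1$ with $e^{-4cA}\leq\Gamma^{-2}$. Let $S_0=\max(S_*,S_A)$ and $S_j=\Gamma^jS_0$ for $j\geq1$. Take $Y$ so large that $b_0(0)\leq S_1^{-2}$, and take a critical solution. Let $t_0=0$, and for $j\geq1$ let $t_j$ be the first time at which $S=S_j$.

We show by induction that $t_j<T$ exists, that the bolt is small on $[0,t_j]$, and that
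\begin{equation}\label{induct}
b_0(t_j)\leq S_{j+1}^{-2}.
\end{equation}
This holds for $j=0$. Suppose it holds for $j$. Since $b_0$ is nonincreasing, the bolt stays small for as long as $S\leq S_{j+1}$. By Lemma \ref{times}(2), $t_{j+1}$ exists, and it is a record time. By Proposition \ref{steady},
\[
K(0,t')\geq\Lambda(0,t')\geq cS_{j+1}=2S_j\qquad\text{for }t'\in[t_{j+1}-A/S_{j+1},\,t_{j+1}].
\]
As $K\leq S_j$ up to time $t_j$, this whole interval lies after $t_j$. Together with \eqref{bolt} we get
\begin{equation}\label{step}
t_{j+1}-t_j\geq A/S_{j+1},\qquad b_0(t_{j+1})\leq e^{-4cA}\,b_0(t_j).
\end{equation}
This gives \eqref{induct} for $j+1$.

Since $S_j\to\infty$, we have $t_j\nearrow T$. Now let $A'\geq1$ be arbitrary. For all large $j$ we have $S_{j+1}\geq S_{A'}$, so \eqref{step} holds with $A'$ in place of $A$. Therefore
\[
\frac1j\log\frac1{b_0(t_j)}\to\infty.
\]
For $t\in[t_j,t_{j+1}]$ we have $b_0(t)\leq b_0(t_j)$ and
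\[
T-t\geq t_{j+2}-t_{j+1}\geq\Gamma^{-j-2}S_0^{-1}.
\]
Hence $b_0(t)=o((T-t)^N)$ for every $N$. The bolt has area $\pi b_0^2$ and curvature $4/b_0^2$, so this proves (1).

For (2), divide the metric by $b_0^2$. Then $0\leq\Lambda\leq K\leq b_0^2S\leq S^{-3}\to0$. The functions $a,b$ solve
\[
a_s=2-Q^2-a^2K,\qquad b_s=Q(1-b^2\Lambda),\qquad a(0)=0,\quad b(0)=1.
\]
So they converge in $C^1$, on bounded intervals of $s$, to the solution with $K=\Lambda=0$. That solution is the Eguchi--Hanson metric. Statement (3) is Lemma \ref{bryant} below, applied to a subsequence of the times $t_j$.
\end{proof}

\section{The tip region}\label{tip}

\subsection{Rescaled limits}
A \emph{test sequence} consists of critical solutions $g_i$ and record times $t_i$, such that the bolt is small on $[0,t_i]$ and $S_i:=S(t_i)\to\infty$. Throughout this section we work with the rescaled flows $S_ig_i(t_i+t/S_i)$, $t\leq0$.

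By Lemma \ref{times}(1), their time intervals exhaust $(-\infty,0]$. On $[0,1]$ they satisfy
\begin{equation}\label{resc}
0\leq\Lambda\leq K\leq1,\qquad\max K(\cdot,0)=1.
\end{equation}
By \eqref{bolt} and Lemma \ref{round},
\begin{equation}\label{resc2}
b_0(t)\leq e^{4|t|}S_i^{-3/2},\qquad1-Q\leq(b_0/b)^4+\epsilon S_i^{-1/4}\sqrt b .
\end{equation}
Moreover $Q>\frac34$ where $b\geq2b_0$. By Lemma \ref{coord}, $\{b^2\leq\frac12\}$ is an interval starting at the bolt, on which $b$ is a coordinate.

\begin{lemma}\label{limit}
A subsequence converges, smoothly on compact subsets of $\{b>0\}$, to the $\ints_2$ quotient of a rotationally symmetric ancient solution on $\real^4$ or $S^4$. This solution is smooth, complete and $\kappa$-noncollapsed, and it has bounded curvature.
\end{lemma}

\begin{proof}
\emph{Convergence.} Fix $r\in(0,1]$ and a compact time interval, and let $i$ be large. Suppose $b(x,t)\geq r$. Then $V(x,t)\geq\frac34r^3$. Since $V$ is nonincreasing in time and $V\leq b^3$, we have $b(x,t')\geq0.9r$ for $t'\in[t-r^2,t]$, and hence $Q(x,t')>\frac34$.

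By the gradient bounds \eqref{bounds}, at these times a ball of radius $\delta r$ about a point of the orbit $x$ is $(1+C\delta)$-bilipschitz to a Euclidean domain. So (P1) gives
\begin{equation}\label{curv}
|\Rm|(x,t)\leq Cr^{-2},
\end{equation}
with $C$ universal. Shi's estimates then bound all derivatives of the curvature.

Use $b$ as the coordinate on $\{b<\frac12\}$, and the signed distance from the orbit $\{b=\frac14\}$ as the coordinate outside $\{b\leq\frac18\}$. In these coordinates the metrics have uniform $C^\infty$ bounds on compact subsets of $\{b>0\}$. So they subconverge to a family of metrics which evolves by Ricci flow up to diffeomorphism. By \eqref{resc2} the limit has $Q\equiv1$, and we lift its cross sections to $S^3$.

Outside the interval $\{b^2\leq\frac12\}$, the function $b$ is bounded below and \eqref{curv} bounds the curvature. Either the equator escapes to infinity, or it remains in the limit, which we then extend by reflection. It remains to fill in the point $b=0$.

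\emph{Regularity at the tip.} As in \cite{Car}, regard $\Lambda$ as a radial function of $X\in\real^6$, with $|X|=b$. In the limit $K=\Lambda\in[0,1]$ and $z:=b_s=1-|X|^2\Lambda$. Equations \eqref{eL} and \eqref{eb} give
\begin{equation}\label{six}
\partial_t\Lambda=z^2\Delta\Lambda+2(1+z)\Lambda\,X\cdot\nabla\Lambda+2(2+z)\Lambda^2,\qquad0<|X|<\tfrac12 .
\end{equation}
View this as a linear equation with bounded drift and bounded source. Its leading coefficient is continuous at $X=0$, with a modulus independent of time.

Multiply $\Lambda$ by a cutoff function in space and time which is spatially constant near $X=0$. The product solves an equation of the same kind, with zero data on the parabolic boundary of a cylinder. Let $w$ be the $W^{2,1}_q$ solution of that problem on the full cylinder, with $q$ large. The difference between the product and $w$ is bounded and solves the homogeneous equation for $X\neq0$. The function $|X|^{-1}$ is a supersolution of that equation, so comparison with its small multiples shows that the difference vanishes.

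Thus $\Lambda$ is of class $W^{2,1}_q$ across $X=0$. By Schauder estimates it is smooth, with bounds independent of time. So $db^2/z^2+b^2g_{S^3}$ is smooth at $b=0$ and has bounded curvature. The radial vector field relating our coordinates to Ricci flow is smooth, vanishes at the tip, and grows at most linearly. Integrating it gives a complete ancient Ricci flow.

\emph{Noncollapsing.} Suppose $|\Rm|\leq r^{-2}$ on a ball of radius $r$. The planes tangent to the orbits have curvature $(1-z^2)/b^2$, so $z^2\geq\frac34$ at the points of the ball where $b\leq r/2$. Hence within distance $0.6r$ of the center there is a point with $b\geq r/2$. Since $|z|\leq1$, the ball of radius $r/4$ about that point has volume at least $\kappa r^4$.
\end{proof}

\subsection{Barriers in the tip region}
The limit does not see the bubble. The next lemma controls the bubble by data on the orbit $\{b=\frac14\}$, with constants that do not depend on the size of the bolt.

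\begin{lemma}\label{barrier}
Let $A>0$, and let $i$ be large in terms of $A$. On $\Omega=\{b\leq\frac14,\ -A\leq t\leq0\}$ the following hold.
\begin{enumerate}
\item If $K\leq\delta$ on $\Omega\cap\{b=\frac14\}$, then $K\leq\delta e^{6(t+A)}+2e^{-(t+A)}$.
\item If $\Lambda\geq\lambda>0$ on $\Omega\cap\{b=\frac14\}$, then $\Lambda\geq\lambda\,(1-2e^{-(t+A)})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W=e^{-(t+A)}(2-16b^2)$. On $\Omega$ we have $0<W\leq2e^{-(t+A)}$, and $W\geq1$ at $t=-A$. By Lemma \ref{coord}, $\lop b^2\leq-4$ on $\Omega$, and so
\[
\lop W\geq62e^{-(t+A)}\geq6W.
\]
By \eqref{bounds} and \eqref{resc}, $\lop K\leq6K$ and $\lop\Lambda\geq0$. Compare $K$ with the supersolution $\delta e^{6(t+A)}+W$, and compare $\Lambda$ with the subsolution $\lambda(1-W)$.
\end{proof}

\subsection{Identifying the limit}

\begin{lemma}\label{bryant}
The ancient solution in Lemma \ref{limit} is a Bryant soliton.
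\end{lemma}

\begin{proof}
By (Z) its curvature operator is nonnegative. If it is not flat, then $R>0$ everywhere and at all times, by the strong maximum principle and uniqueness for bounded curvature. All sectional curvatures agree at the tip, so the curvature operator is positive there. By Hamilton's strong maximum principle it is positive everywhere. In view of (B), it suffices to exclude the compact and flat cases.

Suppose the limit is compact. Then it has positive curvature. At $t=0$ it has $b_{ss}<0$ away from the tips, and $b_s>0$ between the tip and the equator. By smooth convergence, for large $i$ the inequalities defining a monotone metric hold on $\{b\geq\frac14\}$. They hold on $\{b\leq\frac14\}$ by Lemma \ref{coord}. So $g_i(t_i)$ is monotone, which contradicts criticality.

Suppose the limit is flat. Then $K\to0$ on compact subsets of $\{b>0\}$. Apply Lemma \ref{barrier}(1), letting first $i\to\infty$ and then $A\to\infty$. This shows that at time $0$, $K\to0$ uniformly on $\{b\leq\frac14\}$ as well.

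Let $x_1$ be the first orbit at which $b(\cdot,0)=r:=3/\theta$. For large $i$ we have $K<1$ on $[0,x_1]$, so by \eqref{resc} we have $K=1$ at some point of $(x_1,1]$. At that point $a\leq2$, by \eqref{bounds}. On $[x_1,1]$ we have $b^2>\frac12$, and hence $Q>\frac34$. So that point has $b<\frac83<\theta r$. Near $x_1$ the metrics converge smoothly to a flat metric with $Q\equiv1$. Therefore $g_i(t_i)$ is pinched for large $i$, which again contradicts criticality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{steady}]
On a Bryant soliton, the value of $\Lambda$ on the orbit $\{b=\frac14\}$ is positive and independent of time. There is a constant $\lambda_*\in(0,1)$ which bounds this value from below for all limits of test sequences. Otherwise a diagonal argument would give a test sequence whose limit has $\Lambda=0$ on that orbit at time $0$, contrary to Lemma \ref{bryant}.

Put $c=\lambda_*/8$, and suppose that for some $A$ no number $S_A$ works. Then there is a test sequence every member of which violates the conclusion. By Lemma \ref{times}(1), $t_i\geq A/S_i$ for large $i$. After passing to a subsequence, Lemmas \ref{limit} and \ref{bryant} give $\Lambda\geq\lambda_*/2$ on $\{b=\frac14\}$ for $t\in[-A-1,0]$. By Lemma \ref{barrier}(2), with $A+1$ in place of $A$,
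\[
\Lambda(0,t)\geq\tfrac12\lambda_*(1-2e^{-1})\geq c\qquad\text{for }t\in[-A,0].
\]
Undoing the rescaling gives the conclusion of the proposition for large $i$, a contradiction.
\end{proof}

\appendix
\section{Derivation of the evolution equations}\label{app}
For functions $f,h$ of $x$ and $t$ we have
\[
\Box(fh)=f\Box h+h\Box f-2f_sh_s,\qquad\Box e^f=e^f(\Box f-f_s^2).
\]
The last equation in \eqref{rf} gives $\Box(f_s)=(\Box f)_s-(\alpha^2+2\beta^2)f_s$. Applying this to $\log a$ and $\log b$ yields
\begin{equation}\label{ab}
\begin{aligned}
\Box\alpha&=-\Big(\frac{4Q^2}{b^2}+\alpha^2+2\beta^2\Big)\alpha+\frac{8Q^2}{b^2}\beta,\\
\Box\beta&=\Big(\frac{8u}{b^2}-\alpha^2-2\beta^2\Big)\beta+\frac{4Q^2}{b^2}\alpha.
\end{aligned}
\end{equation}
Below we use $b^2\alpha\beta=p\xi$ and $b^2\beta^2=Q^2\xi^2$.

Equation \eqref{eQ} follows from $\Box\log Q=4u/b^2$. Equation \eqref{eV} follows by adding $\frac12R$, from \eqref{scal}, to $\partial_t\log a+2\partial_t\log b$. Since $\lop=\Box-2\alpha\partial_s$ and $\Box b^2=-8+4Q^2-4Q^2\xi^2$, we get \eqref{eb}. At $s=0$ both $b_{ss}$ and $\alpha b_s$ equal $2\xi/b$. So $\partial_tb^2=8(\xi-1)$ there, which is \eqref{bolt}.

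For $\Lambda$, let $\lop_1=\lop+4\beta\partial_s$. Write $\xi=\beta\cdot b^2/a$, and use \eqref{ab} together with $\Box\log(b^2/a)=(6Q^2-8)/b^2$. This gives
\[
b^2\lop_1\xi=(4p-2Q^2\xi)(1-\xi^2).
\]
Also $\lop_1b^2=-8+4Q^2+4Q^2\xi^2-4p\xi$. Since $-\lop_1\xi=\lop_1(b^2\Lambda)=b^2\lop\Lambda+\Lambda\lop_1b^2$, we find
\[
b^2\lop\Lambda=\Lambda\big(4(2-Q^2-p)+2Q^2\xi(1-\xi)\big),
\]
which is \eqref{eL}.

For $K$, let $\lop_2=\lop+4\alpha\partial_s$. From $p=a\alpha$ and the equations above,
\begin{gather*}
b^2\lop_2p=Q^2(-6p-2p\xi^2+8Q^2\xi),\qquad b^2\lop_2Q^2=Q^2(8u+4p\xi-4Q^2\xi^2),\\
b^2\lop_2a^2=-4Q^2a^2.
\end{gather*}
Adding the first two, and recalling that $a^2K=2-Q^2-p$, gives
\[
b^2\lop_2(a^2K)=Q^2\big(-4a^2K+2(1-\xi)^2(p+2Q^2)\big).
\]
Since $\lop_2(a^2K)=a^2\lop K+K\lop_2a^2$, the terms linear in $K$ cancel, and we obtain \eqref{eK}.

\end{document}
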